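\documentclass[12pt]{amsart}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Newt}{Newt}

\newcommand{\oo}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\renewcommand{\AA}{\mathbb{A}}
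\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\be}{\mathbf{e}}

\begin{document}

\title[Toric specializations and torus charts in higher dimensions]
{Toric Specializations and Torus Charts\\ in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
\noindent Corti conjectured that the toric specializations of a generic klt Fano variety are exactly those given by the torus charts of one polarized cluster variety, and established this for surfaces. I show that the conjecture holds in every dimension up to a finite ambiguity: the toric specializations of a generic klt Fano variety all come from finitely many cluster varieties, each polarized by a regular function, and the torus charts of any such cluster variety all give specializations of a single Fano variety.

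For a smooth Fano threefold one cluster variety is enough. The full conjecture follows for $72$ of the $105$ families. In particular, the toric specializations of $\PP^3$ are given precisely by the Newton polytopes of the Laurent polynomials obtained from $x+y+z+1/xyz$ by a birational change of variables.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:intro}

The ground field is $\CC$, and Fano varieties have dimension $n\geq 2$.

\smallskip

In~\cite{Co}, Corti proposed a description of all the toric specializations of a Fano variety in terms of a cluster variety. The main theorem of that paper, which builds on work of Hacking, Kasprzyk--Nill--Prince, Lutz and Lai--Zhou, confirms the proposal for surfaces. Its proof uses the Torelli theorem for Looijenga pairs and the fact that a log Calabi--Yau surface occurs in its own mirror family, so it is confined to dimension~$2$.

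I have two goals here. The first is to prove both directions of the conjecture in all dimensions, at the cost of using finitely many cluster varieties, one for each \emph{cusp} of the moduli of anticanonical pairs. The second is to show that for a smooth threefold a single cusp matters, and to deduce the conjecture itself for $\PP^3$ and most other Fano threefolds.

\subsection{The conjecture and the results}

Fix dual lattices $N$, $M$ of rank $n$ and write $\TT^\star=\Spec\CC[N]$. A lattice polytope $P\subset N_\RR$ is \emph{Fano} if its vertices are primitive and $0$ is an interior point. Its face fan defines a toric Fano variety $X_P$, with toric boundary $B_P$.

The $\QQ$-Gorenstein (qG) families of klt Fano varieties form an algebraic stack $\cM$, locally of finite type~\cite{Ko23}. A \emph{generic} Fano variety $X$ is one that represents the generic point of an irreducible component of $\cM$. The \emph{toric specializations} of $X$ are the $X_P$ lying on this component. I denote by $\fT(X)$ the set of their isomorphism classes.

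\begin{dfn}[\cite{Co}]
Let $(Y,D)$ be a projective $\QQ$-factorial dlt pair with $D$ reduced and $K_Y+D\sim0$, and put $U=Y\setminus D$. A \emph{torus chart} is a rational map $j\colon\TT^\star\dasharrow U$ that is an open embedding away from a subset of codimension $\geq2$. A \emph{cluster variety} is a $U$ together with a reference torus chart. A \emph{polarization} assigns a Fano polytope $p(j)$ to each torus chart, in such a way that mutations of charts go to the corresponding mutations of polytopes.
\end{dfn}

\begin{con}[Corti]
\label{con:main}
For every generic klt Fano variety $X$ there is a polarized cluster variety such that $\fT(X)=\{X_{p(j)}\mid j\text{ is a torus chart}\}$.
\end{con}

As in~\cite{Co}, the existence of toric specializations is not at issue, and I read the conjecture as a statement about those $X$ that have one. All my polarizations come from functions.

\begin{dfn}
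A \emph{Fano polynomial} is an $f\in\CC[N]$ whose Newton polytope is Fano. A Laurent polynomial is \emph{equivalent} to $f$ if it equals $f\circ\varphi$ for a birational map $\varphi\colon\TT^\star\dasharrow\TT^\star$. I write $\fT(f)$ for the set of isomorphism classes of the $X_{\Newt f'}$ with $f'$ equivalent to $f$.
\end{dfn}

\begin{pro}
\label{pro:Uf}
Let $f$ be a Fano polynomial. There is a cluster variety $U_f$ on which $f$ is regular, and whose torus charts are exactly the birational maps $j\colon\TT^\star\dasharrow U_f$ for which $f\circ j$ is a Laurent polynomial. The formula $p(j)=\Newt(f\circ j)$ defines a polarization, and the set of all $X_{p(j)}$ is $\fT(f)$.
\end{pro}

Thus an equality $\fT(X)=\fT(f)$ proves Conjecture~\ref{con:main} for $X$. Here are the results.

\begin{thm}
\label{thm:A}
Let $X$ be a generic klt Fano variety of any dimension. There are finitely many Fano polynomials $f_1,\dots,f_r$ such that
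\[
\fT(X)\subset\fT(f_1)\cup\dots\cup\fT(f_r).
\]
If, for general $B\in|-K_X|$, the pair $(X,B)$ has a zero-dimensional lc centre, then one polynomial suffices.
\end{thm}

\begin{thm}
\label{thm:B}
For every Fano polynomial $f$, in any number of variables, there is a generic klt Fano variety $X'$ such that $\fT(f)\subset\fT(X')$.
\end{thm}

\begin{thm}
\label{thm:C}
Let $X$ be the generic member of one of the $105$ families of smooth Fano threefolds.
\begin{enumerate}[(1)]
\item There is a single Fano polynomial $f$ such that $\fT(X)\subset\fT(f)$.
\item If some toric specialization of $X$ lies on only one irreducible component of $\cM$, then $\fT(X)=\fT(f)$, and Conjecture~\ref{con:main} holds for $X$.
\item The hypothesis of (2) holds for the following $72$ families: the $18$ toric threefolds; the $44$ other families with a terminal Gorenstein toric specialization; the prime threefolds of genus $2\leq g\leq9$; the cubic threefold; and the quartic double solid.
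\end{enumerate}
\end{thm}

\begin{exa}
Take $X=\PP^3$. Since $X$ is one of its own toric specializations, we can choose $f$ in Theorem~\ref{thm:C} so that $\Newt f$ is the simplex of $\PP^3$. Adding a constant and rescaling do not change $\fT(f)$, so
\[
\fT(\PP^3)=\fT\Bigl(x+y+z+\frac1{xyz}\Bigr).
\]
This is the threefold counterpart of the description of the toric specializations of $\PP^2$ by Markov triples.
\end{exa}

\begin{rem}
Let me say what was known before.
\begin{enumerate}[(1)]
\item Ilten and Petracci~\cite{Il,Pe} join by a pencil the two toric varieties on either side of one mutation. For cluster algebras and polyptych lattices satisfying suitable hypotheses, families with many toric fibres are constructed in~\cite{GHKK,EHM}. Theorem~\ref{thm:B} needs no hypothesis on $U_f$, and it includes the charts that cannot be reached by mutations.
\item In the direction of Theorems~\ref{thm:A} and~\ref{thm:C}, the results that I know in dimension $\geq3$ restrict the toric variety: it is terminal Gorenstein in~\cite{Ga}, Gorenstein in~\cite{CI16,KKPS}, and a weighted projective space in~\cite{DLT,CL}. On the mirror side, \cite{ACGK} shows that Minkowski polynomials in three variables with the same period are related by mutations.
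\end{enumerate}
\end{rem}

\begin{rem}
Three things are \emph{not} proved here. I do not show that one can always take $r=1$ in Theorem~\ref{thm:A}. Without a hypothesis like that of Theorem~\ref{thm:C}(2), I do not show that the variety $X'$ attached to $f_i$ by Theorem~\ref{thm:B} is $X$; this is the only missing step for the other $33$ families of threefolds. Finally, I make no claim that mutation graphs are connected.
\end{rem}

\subsection{Contents of the rest of the paper}

Sec.~\ref{sec:loops} builds an algebra of theta functions out of formal loops. In Sec.~\ref{sec:charts} I apply the construction to $U_f$ and obtain Theorem~\ref{thm:B}. In Sec.~\ref{sec:cusps} I apply it to the total space of a degenerating family of pairs $(X,B)$. A toric fibre then produces a torus in the spectrum of the algebra, and the main point is that the function field does not change as the degeneration moves within a cusp. Sec.~\ref{sec:threefolds} finds the relevant cusp for threefolds from the periods of K3 surfaces.

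\subsection*{Sources}

The idea that a mirror ring has a basis indexed by lc places, and degenerates to a Stanley--Reisner ring, is due to Gross--Hacking--Keel, Gross--Siebert and Keel--Yu~\cite{GHK,GS,KY}. Budur~\cite{Bu} has recently constructed mirrors of positive log Calabi--Yau pairs from loop spaces, and I claim no priority for that idea. I need a version that allows singular and non-affine varieties over a base, so I give a construction from scratch. It borrows the finite-dimensional models of Drinfeld~\cite{Dr}, the factorization of Kapranov--Vasserot~\cite{KV}, and the dimension count of Ein--Lazarsfeld--Musta\c{t}\u{a}~\cite{ELM}; multiplication by colliding points also appears in~\cite{BFN}. The statement about Newton polytopes in Proposition~\ref{pro:toric} has a symplectic precursor in the work of Galkin--Mikhalkin~\cite{GM}. The proof of Lemma~\ref{lem:skeleton} follows Nicaise--Xu~\cite{NX}.

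\section{Theta functions from loops}
\label{sec:loops}

Unless I say otherwise, a \emph{valuation} is $v=\mu\ord_E$, where $\mu\geq0$ is an integer and $E$ is a prime divisor on some normal model. Given a rational form $\Omega$ of top degree, I put $A(v)=\mu(1+\ord_E\Omega)$.

\subsection{The statement}

Fix the following data:
\begin{enumerate}[(1)]
\item a smooth affine variety $V$ of dimension $d$, with an \'etale map $x\colon V\to\AA^d$ and a nowhere vanishing $d$-form $\Omega$;
\item a morphism from $V$ to an affine variety $W$, such that $A(v)\geq0$ for every \emph{admissible} valuation $v$, that is, one that is nonnegative on $\oo(W)$;
\item a finite set $\cE$ of admissible prime divisors $e$, not centred on $V$, with $A(e)=1$.
\end{enumerate}
Choose a smooth $Y\supset V$, projective over $W$, with snc boundary $Y\setminus V$. The admissible valuations with $A=0$ are the integral points $\Sigma(\ZZ)$ of a subcomplex $\Sigma$ of the cone complex of $Y$.

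\begin{dfn}
A \emph{toroidal patch} with cone $C$ is a variety $Y'$ birational to $V$, with an \'etale map to the affine toric variety of $C$, such that: the preimage of each orbit is irreducible and nonempty; $\Omega$ is a unit times the pull-back of the invariant form; $\oo(W)\subset\oo(Y')$; and each prime divisor in the preimage of the torus is either a divisor on $V$ or an element of $\cE$.
\end{dfn}

Each lattice point of $C$ then determines an element of $\Sigma(\ZZ)$ centred on $Y'$.

\begin{thm}
\label{thm:theta}
For $p,q,r\in\Sigma(\ZZ)$ and $\be=(e_1,\dots,e_l)\in\cE^l$, $l\geq0$, there are integers $c^r_{pq\be}\geq0$, zero for all but finitely many $r$ when $p,q,\be$ are fixed, with the following properties.
\begin{enumerate}[(1)]
\item The formula
\[
\theta_p\theta_q=\sum_{l\geq0}\frac1{l!}\sum_{\be\in\cE^l}t_{e_1}\cdots t_{e_l}\sum_r c^r_{pq\be}\,\theta_r
\]
defines a commutative associative product on $\bigl(\bigoplus_p\CC\theta_p\bigr)[[t_e: e\in\cE]]$.
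\item If $c^r_{pq\be}\neq0$, then $r(g)\geq p(g)+q(g)+\sum_ie_i(g)$ for all $0\neq g\in\oo(V)$. In particular, equality holds if $g$ is a unit.
\item If $p,q$ lie in the cone of a toroidal patch $Y'$, then $c^{p+q}_{pq\be}>0$ for some $\be$ all of whose entries are divisors on $Y'$.
\end{enumerate}
\end{thm}

The proof comes after three lemmas.

\subsection{Cylinders}

Given elements $z_1,\dots,z_k$ of a $\CC$-algebra $\mathsf A$, put $h=\prod(z-z_i)$ and $O_h=\varprojlim\mathsf A[z]/h^j$. A \emph{loop} with punctures $z_i$ is a homomorphism $\gamma\colon\oo(V)\to O_h[1/h]$. Choose generators $g_1,\dots,g_s$ of $\oo(V)$ that include the $x_i$. The tuples $(z_1,\dots,z_k,\gamma)$ with all $\gamma(g_i)\in h^{-m}O_h$ form an affine scheme $\cL^m_k$, and I write $\cL_k=\bigcup_m\cL_k^m$.

\begin{lem}
\label{lem:slice}
For $\ell\gg m$, the additive group $G_\ell=(h^\ell O_h)^d$ acts on $\cL^m_k$ by translating $\gamma(x)$, and $\cL^m_k$ is a trivial $G_\ell$-bundle over a scheme of finite type.
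\end{lem}

\begin{proof}
Let $\xi\in G_\ell$ act by Taylor's formula $g\mapsto\sum_\alpha\xi^\alpha\gamma(\partial_x^\alpha g)/\alpha!$. The derivative $\partial_x^\alpha g_i$ is a polynomial in the generators of degree at most $1+c|\alpha|$, for a constant $c$. So, for $\ell>mc$, the series converges and respects the bound on poles. A slice for the action is cut out by requiring that the $h$-adic expansion of $\gamma(x)$ have no terms of order $\geq\ell$.

Since $x$ is \'etale, there are polynomials $\Phi_i(x,g)$ that restrict to $g_i$ on $V$ and whose derivatives $\partial\Phi_i/\partial g_j$ vanish on $V$. If $\bar g\equiv\gamma(g)$ modulo $h^j$, then $\Phi(\gamma(x),\bar g)\equiv\gamma(g)$ modulo $h^{2j-c'}$, with $c'$ independent of $j$. Hence, on the slice, all the coefficients of $\gamma(g)$ are polynomials in finitely many of them.
\end{proof}

A \emph{cylinder} is an integral closed subscheme $Z\subset\cL^m_k$ that is $G_\ell$-invariant for large $\ell$. It is the product of a variety $Z/G_\ell$ and an infinite-dimensional affine space. Therefore a nonzero function of $z_1,\dots,z_k$ on $Z$ has a divisor, which is a finite sum of cylinders. The multiplicities are lengths of local rings, and do not depend on $x$, $m$ or $\ell$.

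For a loop $\gamma$ over a field, let $\ord_\gamma g$ be the sum of the orders of $\gamma(g)$ at the distinct punctures. If $h^j\gamma(g)\in O_h$, then
\[
\ord_\gamma g+jk=\sup_i\dim O_h/(h^i,h^j\gamma(g)).
\]
It follows that $\ord_\gamma g$ \emph{can only increase under specialization}, and that it is constant on a cylinder if $g$ is a unit. With $J=dx_1\wedge\dots\wedge dx_d/\Omega$, define
\[
\dim Z=\dim(Z/G_\ell)-dk\ell+\ord_\gamma J\qquad(\gamma\in Z).
\]
This is independent of $\ell$, and a prime divisor on $Z$ has dimension $\dim Z-1$. The locus $z_1=z_2$ in $\cL_k$ is $\cL_{k-1}$, with the same cylinders and dimensions.

Suppose that the punctures are split into groups. Over the open set where punctures from different groups are distinct, $O_h$ is a product. Hence $\cL_k^m$ and $G_\ell$ are products over the groups there, and dimensions add. I refer to this as \emph{factorization}. Also $\cL_1=\AA^1\times\cL$, where $\cL$ is the space of loops with one puncture at $0$.

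For $v=\mu\ord_E$, let $\gamma_v\in\cL$ be the generic arc having contact order $\mu$ with $E$, and let $Z_v$ be its closure. For $v=0$, take the generic arc of $V$.

\begin{lem}
\label{lem:Zv}
The set $Z_v$ is a cylinder of dimension $-A(v)$. If $\gamma\in\cL$ is a loop over a field $\KK$ and $\gamma(\oo(W))\subset\KK[[z]]$, then $\gamma\in Z_v$ for some admissible $v$.
\end{lem}

\begin{proof}
Take \'etale coordinates $y_1,\dots,y_d$ with $E=\{y_1=0\}$. The arcs with contact order $\mu$ form an irreducible pro-smooth scheme. Its tangent space at an arc over $\KK$ is the $\KK[[z]]$-lattice spanned by $y_1\partial_{y_1},\partial_{y_2},\dots,\partial_{y_d}$. In the basis $\partial_{x_i}$, the determinant of these vectors has order $v(J)+A(v)$ at the generic arc. By generic smoothness, the image in $\cL^m/G_\ell$ has dimension $d\ell-v(J)-A(v)$ for $\ell\gg0$. This grows by $d$ with each increase of $\ell$, so the closure of the image at level $\ell+1$ is the full preimage of that at level $\ell$. The first assertion follows; the case $v=0$ is clear.

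A loop as in the second assertion extends to an arc of $Y$. After toroidal blow-ups it meets at most one boundary component $E$, with contact order $\mu$ say, and then it is a specialization of $\gamma_{\mu\ord_E}$.
\end{proof}

Let $Z_{v_1\dots v_k}\subset\cL_k$ be the closure of the locus where the punctures are distinct and the loop at $z_i$ lies in $Z_{v_i}$. It is a cylinder of dimension $k-\sum A(v_i)$. In particular $Z_{pq\be}$ has dimension $2$, whatever the length of $\be$. Write $\Delta_r=\AA^1\times Z_r$ for the cylinder of dimension $1$ on which all the punctures coincide. \emph{I define $c^r_{pq\be}$ to be the coefficient of $\Delta_r$ in the divisor of $z_1-z_2$ on $Z_{pq\be}$.} It is symmetric in $p,q$ and in the entries of $\be$.

\begin{lem}
\label{lem:collision}
For $p_1,\dots,p_k\in\Sigma(\ZZ)$ and $\be\in\cE^l$, the divisor of $z_1-z_2$ on $Z_{p_1\dots p_k\be}$ is
\[
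\sum_{I\subset\{1,\dots,l\}}\ \sum_{r\in\Sigma(\ZZ)}c^r_{p_1p_2\be_I}\,Z_{rp_3\dots p_k\be_{I^c}}.
\]
\end{lem}

\begin{proof}
Take a component of the divisor, and group together the punctures that coincide at its generic point. By factorization, near this point the component is the product of a divisor $Z'$ in the factor containing $z_1,z_2$ with the whole of each other factor. The punctures are generically distinct in a whole factor, so the other groups are singletons.

Let $k'\geq2$ be the number of $p_i$ in the first group. Then $\dim Z'=k'-1$. By invariance under translation in $z$ we have $Z'=\AA^1\times Z''$, with $\dim Z''=k'-2$. The condition $\gamma(\oo(W))\subset O_h$ is closed, so Lemma~\ref{lem:Zv} gives an admissible $r$ with $Z''\subset Z_r$. Hence
\[
0\leq k'-2\leq-A(r)\leq0.
\]
Thus $k'=2$, $r\in\Sigma(\ZZ)$ and $Z''=Z_r$. The multiplicity is computed in the first factor.
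\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
(1) By Lemma~\ref{lem:collision}, the Cartier divisors $z_1=z_2$ and $z_2=z_3$ on $Z_{p_1p_2p_3\be}$ have no common component. Their intersection cycle therefore does not depend on the order in which they are taken~\cite[Theorem~2.4]{Fu}. The coefficient of $\Delta_r$ gives
\[
\sum_{I,r'}c^{r'}_{p_1p_2\be_I}c^r_{r'p_3\be_{I^c}}=\sum_{I,r'}c^{r'}_{p_2p_3\be_I}c^r_{p_1r'\be_{I^c}},
\]
which is associativity.

(2) This is the semicontinuity of $\ord_\gamma g$.

(3) Let $y_1,\dots,y_d$ be a basis of characters of the patch. Take power series $u_1,\dots,u_d\in\KK[[z]]$ with algebraically independent coefficients, where $\KK$ is algebraically closed. As $p,q\in C$, the formula
\[
y_i=z^{p(y_i)}(z-\epsilon)^{q(y_i)}u_i(z)
\]
maps $\Spec\KK[[z,\epsilon]]$ to the toric variety of $C$. Lift it to a map $\Gamma$ into $Y'$. The restriction of $\Gamma$ to $\epsilon=0$ is $\gamma_{p+q}$. Let $z=w_j(\epsilon)$, $1\leq j\leq l$, be the Puiseux branches, other than $z=0$ and $z=\epsilon$, along which $\Gamma$ meets a divisor of $\cE$. After writing $\epsilon$ as a power of $\tau$, the map $\Gamma$ is a $\KK[[\tau]]$-point of $\cL_{2+l}$ with punctures $0,\epsilon,w_1,\dots,w_l$.

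At any one puncture, the Taylor coefficients of the $u_i$ are algebraically independent over $\CC(\tau)$, because their values at $\tau=0$ are independent over $\CC$. So the loops at $0$ and $\epsilon$ are $\gamma_p$ and $\gamma_q$. For each $\nu$, the $\nu$-jet of $y$ at $w_j$ and the element $w_j$ together determine the $\nu$-jet of $u$. Hence the jet of $y$ has transcendence degree at least $d(\nu+1)-1$. It is centred on a divisor $e_j\in\cE$, so it is the generic jet centred on $e_j$. Thus the generic point of $\Gamma$ lies in $Z_{pq\be}$, and so does its limit $\gamma_{p+q}$. It follows that $\Delta_{p+q}\subset Z_{pq\be}$, and by dimension it is a component of $z_1=z_2$.
\end{proof}

\begin{rem}
\label{rem:twist}
The actual values of the constants will not matter. Indeed, suppose that a commutative algebra has a basis indexed by the lattice points of a convex cone, with $\theta_p\theta_q\in\CC^\times\theta_{p+q}$. The ratios of nonzero homogeneous elements form an abelian extension of a lattice by $\CC^\times$. This splits, so after rescaling the basis we have the monoid algebra.
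\end{rem}

\section{From torus charts to specializations}
\label{sec:charts}

In this section $\Omega$ is the invariant form on $\TT^\star$. Thus $A\geq0$, with equality exactly at the toric valuations $v\in M$. A Fano polynomial has a pole along every nonzero toric valuation.

\begin{proof}[Proof of Proposition~\ref{pro:Uf}]
Let $\bar Y$ be a smooth projective toric compactification of $\TT^\star$. Choose a resolution $\hat Y\to\bar Y$ of the map $f\colon\bar Y\dasharrow\PP^1$ that is an isomorphism over the torus and has snc boundary. The form $\Omega$ has no pole on $f^{-1}(\AA^1)$. Hence a prime divisor $e$ with $A(e)=1$ and $e(f)\geq0$ cannot be exceptional over $\hat Y$.

Let $\hat D$ be the sum of the boundary components other than these $e$. Then $K_{\hat Y}+\hat D\sim\sum_{E\subset\hat D}A(E)E$ is effective and exceptional over $\bar Y$. By~\cite[Theorem~1.8]{Bi}, a minimal model program over $\bar Y$ contracts exactly its support. The result is a $\QQ$-factorial dlt pair $(Y,D)$ with $\divi\Omega=-D$. The variety $U_f=Y\setminus D$ contains $\TT^\star$, and its prime divisors are exactly the $e$ with $A(e)=1$ and $e(f)\geq0$. In particular $f$ is regular on $U_f$, so it is a Laurent polynomial in every torus chart.

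Conversely, suppose that $f'=f\circ j$ is a Laurent polynomial. The form $j^*\Omega$ has at most simple poles on any model, and each of them is a pole of $f'$. So it is regular on the torus, and hence it is a constant multiple of $\Omega$. Every prime divisor of the new torus is therefore a divisor of $U_f$, and $j$ is a torus chart.

The two tori have the same toric valuations, which gives a piecewise linear bijection $M\to M$ matching $v\mapsto v(f)$ with $v\mapsto v(f')$. A polynomial is Fano if and only if this function is negative away from $0$, and is a primitive linear form on each maximal cone of linearity. So $f'$ is Fano. Finally, a mutation of Laurent polynomials induces the corresponding mutation of Newton polytopes~\cite{ACGK}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Only finitely many components of $\cM$ pass through $X_{\Newt f}$. It is therefore enough to show that, for any finite set of charts $j_i\colon T_i\dasharrow U_f$, the varieties $X_{P_i}$, $P_i=p(j_i)$, are specializations of one point of $\cM$.

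Apply Theorem~\ref{thm:theta} with $V$ an affine open subset common to all the $T_i$, with $W$ a point, and with $\cE$ the set of prime divisors of the $T_i$ that miss $V$. Each chart identifies $\Sigma(\ZZ)$ with $M$. Put $\beta(p)=-p(f)$. Since $e(f)\geq0$ for $e\in\cE$, part (2) of the theorem shows that $\theta_r$ occurs in $\theta_p\theta_q$ only if $\beta(r)\leq\beta(p)+\beta(q)$. In the $i$th chart, the set $\{\beta\leq m\}$ consists of the lattice points of $mP_i^\star$, where $P_i^\star$ is the polar polytope.

Write $\cE_i$ for the set of $e\in\cE$ that are divisors on $T_i$, and let
\[
\cC_i=\CC[t_e: e\in\cE_i][[t_e: e\notin\cE_i]]\subset\CC[[t]].
\]
The coefficient of $\theta_r$ in $\theta_p\theta_q$ lies in $\cC_i$. Indeed, part (2), applied to an equation of $T_i\setminus V$, bounds the number of entries of $\be$ in $\cE_i$ in terms of $p,q,r$ and the other entries. Thus, over the domain $\cC=\bigcap_i\cC_i$, we have a graded algebra
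\[
R=\bigoplus_{m\geq0}R_m,\qquad R_m=\bigoplus_{\beta(p)\leq m}\cC\,\theta_p.
\]
Define $\chi_i\colon\cC\to\CC$ by setting $t_e=1$ for $e\in\cE_i$ and $t_e=0$ otherwise.

I claim that $R\otimes_{\chi_i}\CC$ is the anticanonical ring of $X_{P_i}$. Part (2), applied to the characters of $T_i$, gives $\theta_p\theta_q\in\CC\theta_{p+q}$. By part (3) the product is nonzero unless $p$ and $q$ point in opposite directions. In that case it is still nonzero, because $(\theta_{p'}\theta_p)\theta_q\neq0$ for $p'$ linearly independent of $p$. Remark~\ref{rem:twist} proves the claim.

Localize $\cC$ at $\ker\chi_i$. Multiplication by $\theta_0$ is now invertible on each $R_m$, so a multiple of $\theta_0\in R_0$ is an identity element. Each $R_m$ is free of finite rank. By Nakayama's lemma in each degree, generators and relations of the special fibre lift to generators and relations of $R$. So $R$ is flat and finitely presented, and it descends to a flat graded algebra over a finitely generated subring.

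Near $\chi_i$, the fibres are normal Gorenstein graded rings with canonical module $R(-1)$. The sheaf $\oo(1)$ on their $\Proj$ is invertible in codimension $1$, as this holds on $X_{P_i}$. Hence $\oo(m)=\oo(-mK)$, and we have a qG family of Fano varieties, which are klt near $X_{P_i}$. Over the fraction field of $\cC$ its generic fibre becomes $\Proj(R\otimes\operatorname{Frac}\cC)$, which does not depend on $i$.
\end{proof}

\section{From specializations to torus charts}
\label{sec:cusps}

Let $S$ be a variety, $X$ a geometrically integral klt Fano variety over $\CC(S)$, and $B\in|-K_X|$ a divisor with $(X,B)$ lc. Let $\omega$ be an $n$-form on $X$ with divisor $-B$.

\begin{dfn}
A \emph{degeneration} $(L,a)$ is a finitely generated extension $L$ of $\CC(S)$ with a prime divisor $a$ on a model of $L$.
\begin{enumerate}[(1)]
\item It is \emph{toric with polytope} $P$ if $(X_L,B_L)$ extends to a qG family $(\cX,\cB)$ over the local ring $\oo_a$, with $\cB\in|-K_\cX|$, whose special fibre is $(X_P,B_P)\otimes\CC(a)$.
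\item Put $\Omega=\omega\wedge\eta$ for a top form $\eta$ of $L$. The \emph{skeleton} of $(L,a)$ is the polyhedral complex of real quasi-monomial valuations of $L(X)$ that extend $a$ and minimize $A$. The degeneration is \emph{maximal} if its skeleton has dimension $n$.
\item A \emph{cusp} is a connected closed subset $Z$ of a normal quasi-projective model $\bar S$ of $\CC(S)$, such that every degeneration centred in $Z$ is maximal.
\end{enumerate}
\end{dfn}

The skeleton does not depend on $\eta$. Since $A$ is compatible with finite field extensions, these do not change its dimension. A toric degeneration stays toric when $L$ is enlarged and $a$ is replaced by a divisor that dominates it.

\begin{thm}
\label{thm:cusp}
For each cusp $Z$ there is a Fano polynomial $f$ such that $X_P\in\fT(f)$ whenever $P$ is the polytope of a toric degeneration centred in $Z$.
\end{thm}

I prove this, and deduce Theorem~\ref{thm:A}, at the end of the section.

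\subsection{Skeleta}

Let $W$ be a smooth variety with snc boundary and with function field $L\supset\CC(S)$. A \emph{good model} is a projective toroidal morphism $\cY\to W$, whose generic fibre maps birationally to $X_L$, such that:
\begin{enumerate}[(1)]
\item the open stratum of the generic fibre embeds in $X_L\setminus B_L$, and $\omega$ generates the relative canonical bundle on the open stratum of $\cY$;
\item each cone of $\cY$ maps onto a cone of $W$, and the map on their lattices is surjective;
\item a closed stratum of $\cY$ that is generically finite over its image maps isomorphically onto it.
\end{enumerate}

\begin{lem}
\label{lem:models}
After a finite extension of $\CC(S)$ there is a good model over a projective base. Good models pull back to good models along dominant morphisms $W'\to W$, provided that the boundary of $W'$ contains the preimage of that of $W$.
\end{lem}

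\begin{proof}
For (1) and (2) this is weak semistable reduction and its stability under base change; see~\cite[Theorems~0.3 and~2.1, Lemma~6.2]{AK} and~\cite{ADK}. The strata in (3) are then finite \'etale over their images. Zariski locally, each of them is defined by a monic polynomial, which we lift to an open subset of the base. After adjoining the roots of these finitely many polynomials, the covers become trivial, and they remain so after any further base change.
\end{proof}

Suppose now that $W$ is affine, with trivial canonical bundle and boundary components $S_i=\{s_i=0\}$, and that it carries a good model. Take $\eta$ without zeros or poles off the boundary. The fibres are reduced. So, multiplying $\eta$ by a monomial in the $s_i$, I arrange that the minimum of $A$ on the components over $S_i$ is $0$, for each $i$. Then $A\geq0$ on all valuations centred over $W$, and $\Sigma=\{A=0\}$ is a subcomplex of the cone complex of $\cY$. For a cone $\sigma$ of $W$, or a point $b\in\sigma$, write $\Sigma_\sigma$ or $\Sigma_b$ for its preimage in $\Sigma$.

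\begin{lem}
\label{lem:skeleton}
\begin{enumerate}[(1)]
\item The maximal cones of $\Sigma_\sigma$ all have the same dimension, and they all map onto $\sigma$.
\item If $b\neq0$ is integral and $\dim\Sigma_b=n$, then $\Sigma_b$ is pure, each $(n-1)$-cell lies in at most two $n$-cells, and any two $n$-cells are joined by a sequence of $n$-cells adjacent along $(n-1)$-cells.
\item Whether a degeneration centred on $W$ is maximal depends only on the open stratum containing its centre.
\end{enumerate}
\end{lem}

\begin{proof}
On a toroidal resolution of $\cY$, let $\cD$ be the sum of the boundary components that are vertical, or exceptional over $X$, or components of $B$. Then $K+\cD\sim F=\sum_{E\subset\cD}A(E)E\geq0$. The generic fibre has a good minimal model, namely a dlt modification of $(X,B)$. Subtracting a small multiple of $\divi\prod s_i$ from $\cD$ removes the vertical lc centres. So, by~\cite[Theorem~1.1 and Corollary~2.9]{HX}, a minimal model program over $W$ ends with a dlt pair $(\cY',\cD')$ on which $F$ is semiample.

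There $F$ is vertical, so it is the pull-back of an effective relatively ample $\QQ$-divisor on a birational modification of $W$. This divisor is exceptional, because over each $S_i$ there is a component with $A=0$ and such components are not contracted. By the negativity lemma it is zero. Hence $\divi\Omega=-\cD'$, and $\Sigma$ is the cone over the dual complex of $\cD'$.

Now use~\cite[Theorem~4.40]{Ko13}: among the lc centres whose image contains a given point of $W$, the minimal ones are $\PP^1$-linked, and in particular they have the same dimension and the same image. Apply this at the generic point of the stratum of $\sigma$. There are lc centres over each $S_i$, so the common image is that stratum. This proves (1). For (2), blow up so that $b$ spans a ray. Purity and connectedness follow from the same theorem, and by adjunction an lc centre of relative dimension one contains at most two of relative dimension zero.

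For (3), pull back $\cY$ to a base on which the given degeneration is a divisor. The cones of the pull-back are fibre products, and $A$ pulls back to $A$ up to a linear function on the base. So the skeleton has the dimension of $\Sigma_b$, for some $b$ in the interior of the cone of the stratum. By (1), this does not depend on $b$.
\end{proof}

\subsection{The algebra of a chain}

Fix, once and for all, $0\neq\delta\in\oo(X\setminus B)$ such that $\{\delta\neq0\}$ is \'etale over $\AA^n$. Spread out $X\setminus B$ and $\delta$ over a small open subset of $S$.

I call $W$ as above a \emph{chain} if its boundary is $S_1+\dots+S_c$, where $S_i\cap S_j$ is irreducible for $|i-j|=1$ and empty for $|i-j|>1$, and if the complement $W^\circ$ of the boundary is small enough for the following to hold. It has \'etale coordinates; the total space $\hat V\to W^\circ$ of $X\setminus B$ is affine and klt; $\Omega$ has no zeros or poles on $\hat V$; the open set $V=\{\delta\neq0\}$ is \'etale over $W^\circ\times\AA^n$; and each component of $\hat V\setminus V$ dominates $W$.

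Let $\cE$ be the set of these components and apply Theorem~\ref{thm:theta}. Put
\[
\deg v=(v(s_1),\dots,v(s_c)),\qquad\beta(v)=\max\{0,-v(g_1),\dots,-v(g_s)\},
\]
where the $g_i$ generate $\oo(\hat V)$ over $\oo(W^\circ)$. If $c^r_{pq\be}\neq0$, then
\[
\deg r=\deg p+\deg q,\qquad\beta(r)\leq\beta(p)+\beta(q),\qquad l\leq r(\delta)-p(\delta)-q(\delta).
\]
The map $(\deg,\beta)$ is proper on $\Sigma$, because a valuation on which it vanishes is centred on the klt variety $\hat V$. So each product $\theta_p\theta_q$ is a finite sum, and \emph{I set all $t_e=1$}. The result is a graded $\CC$-algebra $R=\bigoplus_bR_b$ with nonnegative structure constants. Let $R_{b,m}$ be the span of the finitely many $\theta_p$ with $\deg p=b$ and $\beta(p)\leq m$, and write
\[
R_{[b]}=\bigoplus_{k\geq0}R_{kb},\qquad\vartheta=\sum_{D}\theta_D\in R_0,
\]
where $D$ runs over the components of $B_L$.

Choose the snc compactification $Y$ of $V$ over $W$ so that all intersections of boundary components are connected, $\beta$ is linear on cones, and the boundary supports a very ample divisor $H$. Subtracting a multiple of $\divi\delta$, assume that $e(H)<0$ for all $e\in\cE$. From now on, cones and cells of $\Sigma$ are those of $Y$, unless I mention $\cY$. Filter $R$ by giving $\theta_p$ the weight $p(H)$.

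\begin{lem}
\label{lem:SR}
This is a filtration of algebras. In $\gr R$, the product $\theta_p\theta_q$ is a nonzero multiple of $\theta_{p+q}$ if $p,q$ lie in a common cone, and is zero otherwise.
\end{lem}

\begin{proof}
Suppose that $c^r_{pq\be}\neq0$. Theorem~\ref{thm:theta}(2), applied to a general section of $\oo(H)$, gives $r(H)\leq p(H)+q(H)+\sum e_i(H)$. So we have a filtration, and only terms with $l=0$ survive in $\gr R$. For such a term, the same inequality for $\nu H\pm D$, $\nu\gg0$, gives $r(D)=p(D)+q(D)$ for every boundary component $D$. Thus $p,q$ lie in a common cone and $r=p+q$. The converse is Theorem~\ref{thm:theta}(3).
\end{proof}

In particular, multiplication by $\theta_0$ is invertible on each $R_{b,m}$, and a multiple of $\theta_0$ is an identity element.

\subsection{A toric degeneration gives a torus}

\begin{pro}
\label{pro:toric}
Suppose that a boundary component $a=\{s=0\}$ of a chain is a toric degeneration with polytope $P$, and let $v_0$ be the valuation of the special fibre. Then $a$ is maximal, $v_0\in\Sigma(\ZZ)$, and
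\[
R_{[a]}[\theta_{v_0}^{-1}]\cong\CC[N\oplus\ZZ],
\]
graded by the second summand. The image $f_a\in\CC[N]$ of $\vartheta$ has Newton polytope $P$.
\end{pro}

\begin{proof}
By inversion of adjunction~\cite{Ka}, the pair $(\cX,\cB+X_P)$ is lc, so $v_0\in\Sigma(\ZZ)$. For $v\in\Sigma(\ZZ)$ of degree a multiple of $a$, put $\lambda(v)=v(\cB)$. If $j\cB$ is very ample, then $j\lambda(v)$ is the maximum of $-v(g)$ over $g\in H^0(\cX,j\cB)$. So $c^r_{pq\be}\neq0$ implies
\begin{equation}
\label{eq:lambda}
\lambda(r)\leq\lambda(p)+\lambda(q).
\end{equation}
Write $\|u\|=\min\{k\geq0\mid u\in kP\}$ and $C_\epsilon=\{(u,k)\mid\|u\|\leq\epsilon k\}\subset N_\RR\oplus\RR$, for rational $\epsilon>0$.

\smallskip

\textsc{Step 1: a toroidal patch.} The affine scheme $\cU=\cX\setminus\cB$ has a torus as its special fibre. Lift a basis of characters to $y_1,\dots,y_n\in\oo(\cU)$, and their inverses to $y_i'\in\oo(\cU)$. The ring $\cA=\oo(\cU)[1/y_1\cdots y_n]$ satisfies $\cA=\oo_a[y^{\pm1}]+s\cA$. So it is generated over $\oo_a[y^{\pm1}]$ by finitely many $w_j\in s\cA$, and we can write
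\begin{equation}
\label{eq:w}
w_j=sG_j(w),\qquad G_j\in\oo_a[y^{\pm1}][w].
\end{equation}
Let $Y_0$ be the toroidal variety, over a small neighbourhood of the generic point of $a$, defined by the monomials $y^ms^i$ with $(m,i)$ in the dual cone of $C_{\epsilon_0}$. Its boundary is $\{s=0\}$. For small $\epsilon_0$, the coefficients of $sG_j$ are regular on $Y_0$ and vanish on its boundary. So the scheme defined over $Y_0$ by~\eqref{eq:w} restricts to the section $w=0$ over the reduced boundary, and is \'etale over $Y_0$ there.

Let $Y'$ be the connected component of the \'etale locus that contains this section. Away from $s=0$, the scheme~\eqref{eq:w} contains $\Spec\cA$ as a closed subscheme, of the same dimension as $Y'$. Its closure meets the section at the centre of $v_0$. Hence $Y'\setminus\{s=0\}$ is an open subset of $\hat V$, and $v_0$ is the lattice point $(0,1)$. The ratio of $\Omega$ to the invariant form has an effective divisor supported on the boundary, because $A\geq0$. As $A(v_0)=0$ and $(0,1)$ is interior, this divisor is zero. So $Y'$ is a toroidal patch with cone $C_{\epsilon_0}$. In particular $a$ is maximal.

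\smallskip

\textsc{Step 2: for small $\epsilon$, the lattice points of $C_\epsilon$ are the $v$ with $\lambda(v)\leq\epsilon v(s)$.} The module $H^0(\cX,j\cB)$ has a basis of elements of $y^m(1+s\cA)$, with $m\in jP^\star\cap M$. Shrinking $\epsilon_0$, we get $\lambda(u,k)=\|u\|$ on $C_{\epsilon_0}$.

Conversely, suppose that $v(s)=k>0$ and $\lambda(v)\leq\epsilon k$. Any fixed $\phi\in\oo(\cU)$ has a pole of finite order along $\cB$, so $v(\phi)\geq-O(\epsilon)k$. From $y_iy_i'\in1+s\oo(\cU)$ we get $v(y_i)=-v(y_i')=O(\epsilon)k$. The estimate therefore extends to $\phi\in\cA$, and $v(w_j)>0$. For $\epsilon\ll\epsilon_0$, the valuation $v$ is thus centred on $Y'$. Since $A(v)=0$, it is a lattice point of $C_{\epsilon_0}$, and hence of $C_\epsilon$.

\smallskip

\textsc{Step 3: the localization.} Suppose that $p,q\in C_\epsilon$ and that $\theta_r$ occurs in $\theta_p\theta_q$. By~\eqref{eq:lambda}, $r\in C_\epsilon$. Theorem~\ref{thm:theta}(2) for $y_i$ and $y_i'$ gives $r=p+q$, and this term does occur by Theorem~\ref{thm:theta}(3). By Remark~\ref{rem:twist}, the $\theta_p$ with $p\in C_\epsilon$ span the monoid algebra of $C_\epsilon$. For arbitrary $p$, inequality~\eqref{eq:lambda} shows that $\theta_p\theta_{kv_0}$ lies in this subalgebra when $k\gg0$. Inverting $\theta_{v_0}$ gives $\CC[N\oplus\ZZ]$.

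\smallskip

\textsc{Step 4: the Newton polytope.} For large $k$, the monomials of $f_a$ are the $u$ such that $\theta_{(u,k)}$ occurs in $\vartheta\,\theta_{kv_0}$. By~\eqref{eq:lambda} they satisfy $\|u\|\leq1$. Now let $u$ be a vertex of $P$. At the generic point of the corresponding divisor of $X_P$, the scheme $\cX$ is regular and $\cB+X_P$ is snc. Let $D$ be the component of $\cB$ through this point. By Theorem~\ref{thm:theta}(3), the monomial valuation $r=\ord_D+kv_0$ occurs in $\theta_D\theta_{kv_0}$. For large $k$, $r(y_i)$ is the order of $y_i|_{X_P}$ along the toric divisor, so $r=(u,k)$. Nothing cancels, since the structure constants are nonnegative.
\end{proof}

\begin{lem}
\label{lem:independence}
Up to an automorphism of $\TT^\star$, the polynomial $f_a$ does not depend on the chain, and it is unchanged when $L$ is enlarged and $a$ is replaced by a divisor $a'$ dominating it.
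\end{lem}

\begin{proof}
Deleting the other boundary components changes neither $V$ nor $R_{[a]}$. Replacing $W$ by $W\times\AA^j$ multiplies all the cylinders by $O_h^j$, and does not change the structure constants. It remains to treat a log \'etale map $W'\to W$, where $s$ is a unit times $s'^\nu$; this includes shrinking $W$.

On $Z_{pq\be}$, with $p(s)=\nu k_1$ and $q(s)=\nu k_2$, the element $\gamma(s)$ is a unit of $O_h$ times $\pi^\nu$, where $\pi=(z-z_1)^{k_1}(z-z_2)^{k_2}$. A lift of $\gamma$ to $V'=V\times_WW'$, for which $s'$ is a unit times $\pi$, is a section of an \'etale $O_h$-scheme. This is the same as a section modulo $h$. So the space of lifts is \'etale over $Z_{pq\be}$. By Lemma~\ref{lem:Zv} and factorization, its components are the $Z_{p'q'\be'}$ with $p',q',\be'$ restricting to $p,q,\be$.

Multiplicities are preserved by \'etale maps. Hence $\sum c^{r'}_{p'q'\be'}=c^r_{pq\be}$ for each $r'$ that restricts to $r$. In other words, $\theta_p\mapsto\sum_{p'}\theta_{p'}$ is a homomorphism $R_{[\nu a]}\to R'_{[a']}$. It takes $\vartheta$ to $\vartheta'$. By Step~2 above, it takes $\theta_{(u,\nu k)}$ to $\theta_{(u,k)}$ for large $k$. So it identifies $f_a$ with $f_{a'}$.
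\end{proof}

\subsection{Moving along a chain}

In this subsection I assume that every degeneration centred in the boundary of the chain is maximal. Let $\sigma$ be a maximal cone of $W$. I need two consequences of Lemma~\ref{lem:skeleton}.

First, each $p\in\Sigma_\sigma$ lies in a cone of $\cY$ that is contained in $\Sigma$ and maps onto $\sigma$. Moving from $p$ along a short segment in this cone, we find:
\begin{enumerate}
\item[(O)] For $p\in\Sigma_\sigma$ and $b\in\sigma$, some cone of $\Sigma$ contains both $p$ and a point of degree $\deg p+\epsilon b$, with $\epsilon>0$.
\end{enumerate}
Note that if $\theta_p$ occurs in the leading term of $g\in R$, and $y$ lies in a common cone with $p$, then $g\theta_y\neq0$ by Lemma~\ref{lem:SR}. Second:
\begin{enumerate}
\item[(G)] For integral $0\neq b\in\sigma$ and $m\gg0$ there is $\nu>0$ such that, for all integral $b_0$ and $m_0$ with $kb+b_0\in\sigma$ for large $k$, we have $\dim R_{kb+b_0,km+m_0}\sim\nu k^n$.
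\end{enumerate}
To see this, count lattice points in the cones of $\cY$. By property (2) of a good model, the points of a given degree in a cone lie in a full translate of the relative lattice. So their number is governed by the volume of the slice, which varies continuously. This settles the matter except when $b$ is on a boundary ray of $\sigma$ and $b_0$ is not. In that case we also need each $(n+1)$-dimensional cone of $\Sigma$ over the ray to be a face of exactly one $(n+2)$-dimensional cone of $\Sigma_\sigma$. There is at least one by Lemma~\ref{lem:skeleton}(1), and at most one by property (3).

\smallskip

Fix a Fano polynomial $f$. The \emph{ratio field} of a graded domain is the field of ratios of homogeneous elements of equal degree. Call an integral $0\neq b\in\sigma$ \emph{good} if $R_{[b]}$ has a graded prime $\fp$, not containing all elements of positive degree, such that the ratio field of $R_{[b]}/\fp$ is isomorphic to $\CC(N)$ by an isomorphism taking $\vartheta$ to $f$.

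\begin{lem}
\label{lem:domain}
In this situation $\fp=0$.
\end{lem}

\begin{proof}
Suppose not. By (O), $\fp$ has a nonzero homogeneous element of positive degree. For $m\gg0$ consider the graded ring and ideal
\[
\tilde R=\bigoplus_kR_{kb,km},\qquad I=\bigoplus_kR_{kb,km-1}.
\]
Then $I\cap\fp\neq0$ and $I\not\subset\fp$. By Lemma~\ref{lem:SR} the ring $\tilde R$ is finitely generated, and $X_1=\Proj\tilde R/(\tilde R\cap\fp)$ is a projective variety with function field $\CC(N)$. Let $\cI$ be the nonzero ideal sheaf defined on it by $I$. I compute $H^n(X_1,\cI)$ in two ways.

\smallskip

\textsc{Step 1: $H^n(X_1,\cI)\neq0$.} If $g\in I$ is homogeneous, then $\vartheta g^j\in\tilde R$ for large $j$. So $f$ is regular away from the zeros of $I$. On a resolution of $X_1$, the invariant form of $\TT^\star$ has simple poles, all of which are poles of $f$, since $f$ is Fano. Multiplication by this form is therefore a nonzero map $\cI\to\omega_{X_1}$. Now apply Serre duality.

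\smallskip

\textsc{Step 2: $H^n(X_1,\cI)=0$.} The scheme $X_0=\Proj\gr\tilde R$ is a reduced union of toric varieties $X_\kappa$, one for each $n$-cell $\kappa$ of $Q=\Sigma_b\cap\{\beta\leq m\}$. The ideal $I_0=\gr I$ is spanned by the lattice points that do not lie over $\{\beta=m\}$. I use the same letters for graded modules and their sheaves. The Rees construction degenerates $\cI$ flatly to $I_0/J$, where $J=\gr(I\cap\fp)\neq0$. By semicontinuity it is enough to show that $H^n(I_0/J)=0$.

Let $I_\kappa\subset I_0$ be the ideal spanned by the points over the interior of $\kappa$. The quotient $I_0/\bigoplus I_\kappa$ has support of dimension $<n$, so the images of the groups $H^n(I_\kappa)$ generate $H^n(I_0)$. I claim that these images all coincide. Let $\kappa,\kappa'$ meet along an $(n-1)$-cell $\rho$ not contained in $\{\beta=m\}$. No other $n$-cell contains $\rho$, so the points over the interiors of $\kappa$, $\kappa'$ and $\rho$ span an ideal $I_\rho\subset I_0$. The quotient $I_\rho/I_\kappa$ is the sheaf $\oo(K+D_\rho)$ on $X_{\kappa'}$, where $D_\rho$ is the divisor of $\rho$. Its $H^n$ is dual to $H^0(\oo(-D_\rho))=0$. Hence $H^n(I_\kappa)$ surjects onto $H^n(I_\rho)$, and by symmetry so does $H^n(I_{\kappa'})$. The claim follows from Lemma~\ref{lem:skeleton}(2), because $m$ is large.

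As $J\neq0$, the sheaf $I_0/J$ vanishes at the generic point of some $X_\kappa$. The image of $I_\kappa$ in it then has support of dimension $<n$. So the surjection $H^n(I_\kappa)\to H^n(I_0)\to H^n(I_0/J)$ is zero.
\end{proof}

\begin{lem}
\label{lem:step}
Let $b,b'\in\sigma$ be integral and linearly independent, and suppose that no ray of $\Sigma$ has degree strictly between $b$ and $b'$. If $b$ is good, then so is $b'$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:domain}, $R_{[b]}$ is a domain. By (O), some cone $\kappa$ of $\Sigma$ contains an $n$-cell of $\Sigma_b$ and extends in the direction of $b'$. By the hypothesis on rays, $\kappa$ contains a lattice point $y$ whose degree is a positive multiple of $b'$.

I claim that $g\theta_y^j\neq0$ for all $j$ and all nonzero homogeneous $g\in R_{[b]}$. Otherwise multiplication by $\theta_y^j$ kills the multiples of $g$ in $R_{kb,km}$, which by (G) have codimension $o(k^n)$. But by Lemma~\ref{lem:SR} this multiplication is injective on the span of the $\theta_p$ with $p\in\kappa$, so its rank grows like $k^n$. This proves the claim.

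Therefore $R'=\bigoplus_{i,j\geq0}R_{ib+jb'}$ has a graded prime $\fp$ with $\fp\cap R_{[b]}=0$ and $\theta_y\notin\fp$. The ratio field of $R'/\fp$ equals that of $R_{[b]}$. Indeed, if a ratio $g_1/g_2$ with $g_i\in R_{b_0,m_0}$ did not lie in the smaller field, then the sum
\[
g_1R_{kb,km}+g_2R_{kb,km}\subset R_{kb+b_0,km+m_0}
\]
would have dimension $2\dim R_{kb,km}$, contradicting (G).

It follows that $b''=ib+jb'$ is good for all $i,j>0$, with prime $\fp\cap R_{[b'']}$: products of elements of $R_{[b]}$ with powers of $\theta_y$ already give the whole ratio field. By Lemma~\ref{lem:domain}, $\fp\cap R_{b''}=0$. By (O), every nonzero homogeneous element of $R_{[b']}$ has a nonzero multiple in one of these $R_{b''}$. So $\fp\cap R_{[b']}=0$. The count of the previous paragraph, with $b'$ in place of $b$, shows that $R_{[b']}$ has the same ratio field as $R'/\fp$.
\end{proof}

\subsection{Proofs of the theorems}

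\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
We may assume that there is a toric degeneration $(L_1,a_1)$ centred in $Z$. Enlarge $L_1$ so that $a_1$ is the boundary of a chain, and put $f=f_{a_1}$. Let $(L_2,a_2)$ be another one, with polytope $P$.

Choose a finite Galois extension $L_0$ of $\CC(S)$ containing the algebraic closures of $\CC(S)$ in $L_1$ and $L_2$, and the field of Lemma~\ref{lem:models}. Let $\bar S_0$ be the normalization of $\bar S$ in $L_0$, and let $Z_0$ be a connected component of the preimage of $Z$. The Galois group permutes these components transitively. So we can extend $a_i$ to $L_iL_0$, and choose the embedding of $L_0$ in this field, in such a way that $a_i$ is centred in $Z_0$. Both $L_iL_0$ are regular extensions of $L_0$, and hence so is the fraction field $L$ of their tensor product over $L_0$. Extend $a_1$ and $a_2$ to divisors of $L$ that dominate them.

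Take a smooth model of $L$, projective over $\bar S_0$, on which $a_1,a_2$ are divisors and which carries a good model. Its fibres over $\bar S_0$ are connected, so the preimage of $Z_0$ is connected. After blowing up, this preimage is a union of boundary components; if it is the whole variety, choose a connected boundary instead. A shortest sequence of these components from $a_1$ to $a_2$ is the boundary of a chain, on a suitable affine open subset. All degenerations centred in this boundary are maximal.

By Proposition~\ref{pro:toric} and Lemma~\ref{lem:independence}, $a_1$ is good. Finitely many applications of Lemma~\ref{lem:step} show that $a_2$ is good. So $R_{[a_2]}$ is a domain, and its ratio field is identified with $\CC(N)$ in two ways, taking $\vartheta$ to $f$ and to $f_{a_2}$. Thus $f_{a_2}$ is equivalent to $f$, and its Newton polytope is $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
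Assume that $\fT(X)\neq\emptyset$. Choose a family over a variety $S_0$ that dominates the component of $X$ in $\cM$. After shrinking $S_0$, the spaces $H^0(-K)$ form a vector bundle. Let $S$ be its total space and $(X,B)$ the generic pair over it.

Every $X_P\in\fT(X)$ comes from a toric degeneration of this pair. Indeed, there is a qG family $\cX$ over a divisorial valuation ring, with uniformizer $s$, whose special fibre is $X_P$ and whose generic fibre is pulled back from the generic point of $S_0$. Since $H^1(X_P,-K)=0$, the equation of $B_P$ lifts to some $\sigma_0\in H^0(\cX,-K_\cX)$. Take $\cB=\{\sigma_0+s\sum\lambda_i\sigma_i=0\}$, where the $\sigma_i$ form a basis and the $\lambda_i$ are new indeterminates. By inversion of adjunction, this also shows that $(X,B)$ is lc.

Now replace $S$ by the projective base of Lemma~\ref{lem:models}. Toric degenerations are maximal by Proposition~\ref{pro:toric}. By Lemma~\ref{lem:skeleton}(3), an open stratum containing the centre of one of them is a cusp, in an open subset of $S$ where it is closed. There are finitely many strata, so Theorem~\ref{thm:cusp} gives the first assertion.

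If $(X,B)$ has a zero-dimensional lc centre, then $\dim\Sigma_0=n$. By Lemma~\ref{lem:skeleton}(1) every degeneration is then maximal, and the whole of $S$ is a cusp.
\end{proof}

\section{The case of threefolds}
\label{sec:threefolds}

Fix a family of smooth Fano threefolds. Let $\Lambda$ be the Picard group, with the form $(D,D')\mapsto-K\cdot D\cdot D'$. Let $\cF$ be an irreducible component of the smooth stack of triples consisting of a member $X$, a smooth K3 surface $B\in|-K_X|$, and a marking $\Lambda\cong\Pic X$. Let $T$ be the orthogonal complement of the primitive sublattice $\Lambda\subset H^2(B,\ZZ)$. Let $\cK$ be the quotient of the period domain of $T$ by the stable orthogonal group. Beauville~\cite{Be} proves that the period map $\cF\to\cK$ is dominant.

\begin{lem}
\label{lem:fibres}
The general fibre of $\cF\to\cK$ is irreducible.
\end{lem}

\begin{proof}
I may shrink $\cF$. Choose, at its generic point, a sequence $X=X_k\to\dots\to X_0$ of blow-ups of smooth Fano threefolds along smooth curves, where $X_0$ is not such a blow-up. By the classification~\cite{MM,IP} (see~\cite{CCGK} for toric ambient spaces), $X_0$ is one of the following:
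\begin{enumerate}[(a)]
\item a toric variety; or a hypersurface, with nef and big class, in the smooth locus of a projective simplicial toric variety; or a complete intersection in a projective space;
\item the quintic del Pezzo threefold;
\item a prime threefold of genus $g\geq6$, in which case $k=0$.
\end{enumerate}
Fix a very general period point. By the Torelli theorem it determines $B$ with its marking. The image $B_i\subset X_i$ of $B$ is an anticanonical divisor with Du Val singularities. It is the contraction of $B$ by a fixed class in $\Lambda$, so it is determined by $B$. I show by induction that the possible $X_i\supset B_i$ are parametrized by an open subset of an irreducible variety.

In case (a), let $F$ be the smooth locus of the ambient toric variety. The maps $B_0\to F$ with prescribed effect on Picard groups are parametrized by an open subset of a vector space, namely that of the tuples of homogeneous coordinates. Let $D$ be the class of one of the equations of $X_0$. The restrictions $H^0(F,D)\to H^0(X_0,D)\to H^0(B_0,D)$ are surjective, the second by Kawamata--Viehweg vanishing. Over the open set of maps for which the composite is surjective, the equations vanishing on $B_0$ form a vector bundle. Its total space is the required parameter space.

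In case (b), $B_0\subset\PP^6$ is a quadric section of $X_0$. The five Pfaffian equations of $X_0$ span the space of quadrics that take part in the linear syzygies of $B_0$, so $X_0$ is unique.

In case (c), I use~\cite[Theorems~1.1 and~1.3]{BKM}. The general $X$ is a linear section of a Mukai variety, cut also by a quadric when $g=6$, and the embedding of the prime K3 surface $B$ in the Mukai variety is unique up to automorphisms. For $g=12$ the Mukai variety is $X$ itself, recovered as the zero locus in $\Gr(3,7)$ of the $2$-forms that vanish on $B$. What is left is the choice of a linear space, and possibly of a quadric, containing $B$.

For the inductive step, the centre $C$ of $X_{i+1}\to X_i$ is a Weil divisor on $B_i$ whose class is fixed by the marking. So it moves in a projective space. All the members of this linear system have isomorphic ideal sheaves. Hence they form a flat family, and each of their ideals becomes invertible on $B_{i+1}$, which therefore maps to the blow-up. The conditions that $C$ be smooth, that the blow-up be Fano, and that $B_{i+1}$ embed in it as an anticanonical divisor are open.
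\end{proof}

The zero-dimensional boundary components of the Baily--Borel compactification $\bar\cK$ correspond to orbits of primitive isotropic vectors $\pm\gamma\in T$. Call one \emph{standard} if $\gamma$ is also primitive in $T^*$.

\begin{lem}
\label{lem:eichler}
There is exactly one standard point $\infty\in\bar\cK$.
\end{lem}

\begin{proof}
By Eichler's criterion~\cite[Proposition~3.3]{GHS}, it is enough to show that $T$ contains two orthogonal copies of the hyperbolic plane $\mathbb H$. An even indefinite lattice splits off $\mathbb H$ if its rank exceeds the length of its discriminant group by at least $3$~\cite[Corollary~1.13.5]{Ni}. Here the rank is $22-\rho$ and the length is at most $\rho=\operatorname{rk}\Lambda$, which settles $\rho\leq8$. If $\rho=9$ or $10$, then $X$ is the product of $\PP^1$ with a del Pezzo surface, and $\Lambda\supset\mathbb H$. For $\rho=9$ the length is thus at most $7$, which is enough. For $\rho=10$ we have $\Lambda=\mathbb H\oplus E_8(-2)$ and $T=\mathbb H^2\oplus E_8(-2)$.
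\end{proof}

\begin{lem}
\label{lem:standard}
A degeneration of the generic pair of $\cF$ is maximal if and only if it is centred at a zero-dimensional boundary component of $\bar\cK$. A toric degeneration is centred at $\infty$.
\end{lem}

\begin{proof}
In the dlt model of Lemma~\ref{lem:skeleton}, the closure of $B$ is an lc centre, so it contains a minimal one. By adjunction, the degeneration is maximal if and only if the skeleton of the K3 surface $B$ has dimension $2$. This says that its Kulikov model has type III, which is the first assertion.

Now restrict a toric degeneration to a general small disc transverse to $a$, with fibres $(X_t,B_t)$, and put $U_t=X_t\setminus B_t$. Let $\ell$ be the compact $3$-torus in $U_0$, and let $\gamma$ be the compact $2$-torus in the open orbit of a component of $B_P$. The family of pairs is topologically trivial near compact subsets of the locus where $X_P$ and $B_P$ are smooth. So we obtain classes $\ell\in H_3(U_t)$ and $\gamma\in H_2(B_t)$, and $\ell$ is the tube over $\gamma$.

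The class $\gamma$ is isotropic and invariant under monodromy. In the smooth locus of $X_P$ it is homologous to a subtorus of $\ell$. This is rationally null-homologous there, because the circles in the directions of the vertices of $P$ bound discs. Hence $\gamma\in T$. In type III, the invariant part of $T$ is negative semidefinite, and its radical is the isotropic line defining the boundary point. So $\gamma$ spans this line.

It remains to show that $\gamma$ is primitive in $T^*=H_2(B_t)/\Lambda$. The tube map $H_2(B_t)\to H_3(U_t)$ kills $\Lambda$, so it is enough to find a class in $H^3(U_t,\ZZ)$ with value $1$ on $\ell$. Embed $\cX\setminus\cB$ in affine space over the disc by functions $\phi_j$, each of which restricts on $U_0$ to a character or to zero, and put $\psi=\sum|\phi_j|^2$. On $U_0$ this is strictly convex in logarithmic coordinates, so a large sublevel set retracts onto $\ell$. The same holds on $U_t$ for small $t$. Since $\psi$ is a strictly plurisubharmonic exhaustion, $U_t$ is obtained from this sublevel set by attaching cells of dimension $\leq3$. Therefore $H^3(U_t,\ZZ)\to H^3(\ell,\ZZ)$ is surjective.
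\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
(1) Let $S\to\cF$ be the bundle of frames of $H^0(X,-mK_X)$, for large $m$, and let $\bar S$ be a normal projective model of $S$ that maps to $\bar\cK$. By Lemma~\ref{lem:fibres} the general fibre of this map is irreducible. As $\bar\cK$ is normal, the fibre $Z$ over $\infty$ is connected. By Lemma~\ref{lem:standard}, $Z$ is a cusp and every toric degeneration is centred in it. Every toric specialization comes from a toric degeneration of the generic pair, as in the proof of Theorem~\ref{thm:A}. Now apply Theorem~\ref{thm:cusp}.

(2) Theorem~\ref{thm:B} gives $\fT(X)\subset\fT(f)\subset\fT(X')$. The components of $X$ and $X'$ then share a point that lies on only one component, so they are equal.

(3) Terminal Gorenstein Fano threefolds have unobstructed deformations~\cite{Na}. This covers the $18$ smooth toric threefolds, and the $44$ non-toric families shown in~\cite[Theorem~1.7]{Ga} to have a terminal Gorenstein toric degeneration.

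The prime threefolds of genus $3\leq g\leq9$ have Gorenstein toric degenerations that are smooth points of the Hilbert scheme of the anticanonical embedding. These are complete intersections for $g\leq5$, and for $g\geq6$ they degenerate further to unobstructed Stanley--Reisner schemes; see~\cite[Secs.~2--3]{CI14} and~\cite{ILP}.

The three remaining families specialize to the normal toric hypersurfaces
\[
\{x_0^6=x_1x_2x_3y\}\subset\PP(1^4,3),\qquad\{x_0^3=x_1x_2x_3\}\subset\PP^4,\qquad\{y^2=x_0x_1x_2x_3\}\subset\PP(1^4,2).
\]
The sheaf $\oo(1)$ is anticanonical on the first and invertible on the other two. It therefore extends to any qG deformation, and by vanishing so does its section ring. Hence every deformation is a hypersurface of the same degree, and these form an irreducible family.
\end{proof}

\end{document}
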